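\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb R}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\te}{\theta}
\newcommand{\vt}{\vartheta}
\newcommand{\ze}{\zeta}
\newcommand{\A}{\mathcal A}
\newcommand{\ls}{\lesssim}
\newcommand{\lx}{\lessapprox}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Density Concentration and Global Solutions of Large Energy\\ for the Full Compressible Navier--Stokes System in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}

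\begin{document}
\maketitle

\begin{abstract}
We consider the Cauchy problem for a viscous, heat-conducting, ideal polytropic gas in $\R^3$, with vacuum allowed. The heat conductivity is constant, and the viscosities grow essentially like the square root of the temperature. For every positive ratio of bulk to shear viscosity, we prove that a strong solution continues as long as its density stays bounded above. No condition on the temperature or the velocity is needed. The estimates are uniform for large values of this ratio. We deduce global existence and uniqueness for data of arbitrarily large energy and oscillation, provided the bulk viscosity is large and the initial velocity is nearly solenoidal. The shear viscosity and the conductivity may be arbitrarily small.
\end{abstract}

\section{Introduction}

The density $\rho$, velocity $u$ and absolute temperature $\te$ of a viscous, heat-conducting gas satisfy
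\begin{equation}\label{ns}
\begin{cases}
\rho_t+\div(\rho u)=0,\\
\rho(u_t+u\cdot\na u)+\na P=\div\mathbb S,\\
c_v\rho(\te_t+u\cdot\na\te)+P\div u=\kappa\Delta\te+\mathbb S:\mathfrak D(u),
\end{cases}
\end{equation}
where $\mathfrak D(u)$ is the symmetric part of $\na u$. We take the gas to be ideal, polytropic and Newtonian:
\begin{equation}\label{const}
P=R\rho\te,\qquad c_v=\frac R{\gamma-1},\qquad \mathbb S=\mu(\te)\big(2\mathfrak D(u)+b\div u\,I\big).
\end{equation}
Here $R>0$, $\gamma>1$, $\kappa>0$ and $b>-2/3$ are constants. The shear viscosity is $\mu$ and the bulk viscosity is $(b+\frac23)\mu$.

In a gas, viscosity increases with temperature; for hard spheres kinetic theory gives $\mu\sim\sqrt\te$ \cite{CC}. We assume that $\mu$ is smooth, positive and concave on $[0,\infty)$, and that for some $c_0>0$
\begin{equation}\label{mu}
\mu'(\te)\ge c_0(1+\te)^{-\frac12-\sigma},\qquad \frac{(1+\te)\mu'(\te)}{\mu(\te)}\le\frac12-c_0(1+\te)^{-\sigma}.
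\end{equation}
The number $\sigma\in(0,\frac12)$ is a small absolute constant, fixed in Section 3. Examples are
\begin{equation}\label{ex}
\mu(\te)=\mu_0+\mu_1(1+\te)^{\alpha}+\mu_2(1+\te)^{1/2},\qquad \mu_0,\mu_2\ge0,\quad \mu_1>0,\quad \tfrac12-\sigma\le\alpha<\tfrac12 .
\end{equation}
We solve \eqref{ns} in $\R^3$ with
\begin{equation}\label{ic}
(\rho,u,\te)|_{t=0}=(\rho_0,u_0,\te_0),\qquad(\rho,u,\te)\to(1,0,1)\quad\text{as }|x|\to\infty .
\end{equation}

Global regularity for large data is known in one dimension \cite{KS}, and in two dimensions for certain density-dependent bulk viscosities \cite{VK,LS}. In three dimensions, Matsumura--Nishida \cite{MN} treated small smooth perturbations of equilibrium, and Hoff \cite{Hoff} treated small discontinuous ones. Huang--Li \cite{HL} allowed vacuum and large oscillations when the energy is small. Their theorem was carried over, with slip boundary conditions, to bounded domains by Li--L\"u--Wang \cite{LLW} and to exterior domains by Li--Li--L\"u \cite{LLL}. The last paper is our starting point. For large data there is also a theory of weak solutions, under other equations of state \cite{FN}.

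Several three-dimensional results replace small energy by another condition. Wen--Zhu \cite{WZ} assume small mass, or large viscosity and conductivity. Li \cite{JLi} assumes that a scaling-invariant quantity is small. Li--Lu--Shang--Yu \cite{LLSY} assume large density together with density-dependent viscosities. For an incompressible fluid whose viscosity grows with temperature, Mucha--\'Swierczewska-Gwiazda \cite{MS} assume a high initial temperature. In each case the shear viscosity dominates inertia from the start. Danchin--Mucha \cite{DM} showed for barotropic flow that a large bulk viscosity alone suffices in two dimensions. Their three-dimensional theorem presupposes a global regular solution of the incompressible equations.

Large solutions of ideal gas flow can break down. Following Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS}, Gu--Huang \cite{GH} constructed implosions for \eqref{ns} with constant coefficients. Nash \cite{Nash} conjectured that solutions continue unless the density or the temperature becomes infinite. For constant coefficients this was proved by Feireisl--Wen--Zhu \cite{FWZ}, after earlier work of Sun--Wang--Zhang \cite{SWZ} and others. These criteria require a bound on the temperature in addition to the density. The criterion of \cite{FNS}, which allows temperature-dependent coefficients, requires a bound on $\na u$. We show that under \eqref{mu} the upper bound of the density is enough, and use this to construct global solutions of large energy.

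We write $\int f=\int_{\R^3}f\,dx$, $\|f\|_r=\|f\|_{L^r(\R^3)}$, $H^\infty=\bigcap_kH^k$ and $\dot f=f_t+u\cdot\na f$. The initial energy is $C_0=\mathcal E(\rho_0,u_0,\te_0)$, where
\[
\mathcal E(\rho,u,\te)=\int\Big(\frac12\rho|u|^2+R(\rho\log\rho-\rho+1)+c_v\rho(\te-\log\te-1)\Big).
\]
We call the data \emph{admissible} if
\[
\rho_0,\te_0\ge0,\qquad\rho_0-1\in H^1\cap W^{1,4},\qquad(u_0,\te_0-1)\in H^2,\qquad C_0<\infty,
\]
and if there are $g_1,g_2\in L^2$ such that, at $t=0$,
\begin{equation}\label{comp}
\div\mathbb S-\na P=\sqrt{\rho_0}\,g_1,\qquad\kappa\Delta\te+\mathbb S:\mathfrak D(u)-P\div u=\sqrt{\rho_0}\,g_2 .
\end{equation}
Condition \eqref{comp} is automatic when $\inf\rho_0>0$. A \emph{strong solution} on $[0,T]$ satisfies \eqref{ns} almost everywhere, has $\rho,\te\ge0$, and obeys
\begin{equation}\label{class}
\begin{cases}
\rho-1\in L^\infty(0,T;H^1\cap W^{1,4}),\qquad\rho_t\in L^\infty(0,T;L^2\cap L^4),\\
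(u,\te-1)\in L^\infty(0,T;H^2)\cap L^2(0,T;W^{2,4}),\\
(u_t,\te_t)\in L^2(0,T;H^1),\qquad\sqrt\rho\,(u_t,\te_t)\in L^\infty(0,T;L^2).
\end{cases}
\end{equation}

The assumptions \eqref{const}--\eqref{mu} are in force throughout. The first theorem holds for all values of the physical constants.

\begin{theorem}\label{th1}
Let $b>-2/3$. For any admissible data, problem \eqref{ns}, \eqref{ic} has a unique strong solution on a maximal interval $[0,T^*)$, $T^*>0$. If $T^*<\infty$, then
\begin{equation}\label{crit}
\limsup_{t\to T^*}\|\rho(t)\|_\infty=\infty .
\end{equation}
If $(\rho_0-1,u_0,\te_0-1)\in H^\infty$ and $\rho_0,\te_0$ have positive infima, then the solution is $C^\infty$ on $\R^3\times[0,T^*)$, with $\rho,\te>0$.
\end{theorem}

The second theorem rules out \eqref{crit} when the bulk viscosity is large.

\begin{theorem}\label{th2}
Let $M\ge2$ be arbitrary. There are constants $b_0$ and $C$, depending only on $M,R,\gamma,\kappa$ and the function $\mu$, with the following property. If $b\ge b_0$ and the data are admissible with
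\begin{equation}\label{M}
\|\rho_0\|_\infty\le M,\qquad C_0\le M,\qquad\|g_1\|_2\le M,\qquad\|g_2\|_2\le M,
\end{equation}
then $T^*=\infty$ and $0\le\rho\le2M$. Moreover,
\begin{gather}
\sup_{t\ge0}\big(\|u\|_{H^1}+\|u\|_\infty+\|\te-1\|_{H^2}\big)+\int_0^\infty\big(\|\na u\|_2^2+\|\na\te\|_2^2\big)dt\le C,\label{unif}\\
\lim_{t\to\infty}\big(\|u(t)\|_\infty+\|\te(t)-1\|_\infty\big)=0.\label{lim}
\end{gather}
\end{theorem}

Reflection gives the same results for a flat wall with the boundary conditions of \cite{LLL}.

\begin{cor}\label{cor}
The assertions of Theorems \ref{th1} and \ref{th2} about strong solutions hold in the half-space $\{x_3>0\}$ with $u\cdot n=0$, $\curl u\times n=0$ and $\na\te\cdot n=0$ on the boundary, for data satisfying these conditions.
\end{cor}

\begin{remark}
If $\div u_0=0$, then $g_1$ and $g_2$ do not depend on $b$. Hence \emph{every} admissible datum with $\div u_0=0$ has a global solution once $b$ is large. The energy, the vorticity and the oscillations of $\rho_0$ and $\te_0$ are unrestricted, and so is the Reynolds number formed with the shear viscosity. The density may vanish on an open set.
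\end{remark}

\begin{remark}
Theorem \ref{th1} removes the temperature from Nash's alternative for the laws \eqref{mu}. Before the density concentrates, the temperature and the velocity cannot blow up, and a positive density cannot develop vacuum.
\end{remark}

\begin{remark}
The family \eqref{ex} contains laws that are arbitrarily close to a constant on any bounded temperature range, and laws with $\mu(\te)/\sqrt\te\to\mu_2>0$. Constant $\mu$ is not covered; for constant $\mu$, the formal limit $b\to\infty$ in Theorem \ref{th2} would assert global regularity for the incompressible Navier--Stokes equations. We also do not treat the exact law $\mu_2\sqrt{1+\te}$, variable conductivity, or curved boundaries.
\end{remark}

We explain the proof. The viscous heating $w=\mathbb S:\mathfrak D(u)$ is usually estimated as an error. Here it supplies the coercivity, through four observations.
\begin{itemize}
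\item Testing the momentum equation with the Laplacian of the velocity produces the term $\int(-\Delta\mu)|\mathfrak D(u)|^2$. Since $\mu$ is increasing and concave, the temperature equation makes this term control $\|\mathfrak D(u)\|_4^4$ (Lemma \ref{ell}).
\item We estimate material derivatives as Hoff \cite{Hoff} does, but measure $\dot\te$ by $\int\rho\dot\te^2/(1+\te)$. With this weight the leading coupling terms form a positive quadratic form (Lemma \ref{quad}). The weight is that of the Fisher information, which was used with spatial derivatives in thermoelasticity by Bies--Cie\'slak \cite{BC} and in \cite{B+}. Up to small losses, the resulting functional satisfies $\Phi'+c\Phi^{3/2}\le C\Phi^{10/7}$. Since $10/7<3/2$, no smallness is needed.
\item The energy does not control $u$ in vacuum. We test the temperature equation with $|u|(1+\te)^{-1/2}$ and use a Korn inequality with weight $|u|$ to bound $\|u\|_9$ instead.
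\item As in \cite{Des,SWZ}, we subtract from $u$ the field generated by the pressure, so that $\na\rho$ never appears. This leaves a commutator containing the full gradient of the acceleration, whereas only its symmetric part is controlled with the weight $\mu$. Lemma \ref{dual} handles this term by localizing to balls on which the temperature is comparable to a constant.
\end{itemize}

Section 2 contains the inequalities we need. Sections 3 and 4 give the lower- and higher-order estimates, and Section 5 proves the theorems.

\section{Preliminaries}

We use the classical local theory for positive data \cite{MN,Kaw}.

\begin{lemma}\label{loc}
Let $(\rho_0-1,u_0,\te_0-1)\in H^\infty$, $\inf\rho_0>0$ and $\inf\te_0>0$. Then \eqref{ns}, \eqref{ic} has a unique local solution for which $(\rho-1,u,\te-1)$ is smooth in time with values in $H^\infty$ and $\rho,\te$ have positive infima. It can be continued past any finite time up to which $(\rho-1,u,\te-1)$ stays bounded in $H^3$ and these infima stay away from zero.
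\end{lemma}

We call these \emph{smooth solutions}. They satisfy the energy identity
\begin{equation}\label{en}
\mathcal E(\rho,u,\te)(t)+\int_0^t\!\!\int\Big(\frac{\mathbb S:\mathfrak D(u)}{\te}+\kappa\frac{|\na\te|^2}{\te^2}\Big)=C_0 .
\end{equation}
By the continuity equation and the minimum principle, they also satisfy
\begin{equation}\label{low}
\rho\ge e^{-\int_0^t\|\div u\|_\infty}\inf\rho_0,\qquad\te\ge e^{-(\gamma-1)\int_0^t\|\div u\|_\infty}\inf\te_0 .
\end{equation}

We use the Sobolev, Korn and Calder\'on--Zygmund inequalities freely. For $f\in H^\infty$ we also use the Gagliardo--Nirenberg inequalities
\begin{equation}\label{gn}
\|f\|_\infty\le C\min\Big\{\|\na f\|_2^{\frac12}\|\na^2f\|_2^{\frac12},\ \|f\|_9^{\frac37}\|\na f\|_4^{\frac47},\ \|f\|_6^{\frac13}\|\na f\|_4^{\frac23}\Big\}
\end{equation}
and the logarithmic inequality of Beale--Kato--Majda type \cite{BKM}
\begin{equation}\label{bkm}
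\|\na^2\Delta^{-1}f\|_\infty\le C\big(1+\|f\|_2+\|f\|_\infty\log(e+\|\na f\|_4)\big).
\end{equation}
If $\rho\ge0$, then $|\{\rho<\frac12\}|\le4\|\rho-1\|_2^2$. H\"older's and Sobolev's inequalities therefore give, as in \cite{HL,LLL},
\begin{equation}\label{poin}
\|f\|_2\le C\|\sqrt\rho f\|_2+C\|\rho-1\|_2^{2/3}\|\na f\|_2 .
\end{equation}

The next inequality is of a type familiar from the study of the Fisher information \cite{JM}.

\begin{lemma}\label{hess}
If $\ze\ge1$ and $\ze-\sqrt2\in H^\infty$, then
\[
\int\Big(|\na^2\ze|^2+\frac{|\na\ze|^4}{\ze^2}\Big)\le C\int\frac{|\Delta(\ze^2)|^2}{\ze^2}.
\]
\end{lemma}

\begin{proof}
Put $\xi=\ze^{-1/2}\na\ze$ and $Z=\na^2\ze-\xi\otimes\xi$. Integrating $\div(|\xi|^2\na\ze)$ gives
\[
0=\int\big(|\xi|^2\Delta\ze+2\xi\cdot\na^2\ze\,\xi-|\xi|^4\big)=\int\big(|\xi|^2\tr Z+2\xi\cdot Z\xi+2|\xi|^4\big).
\]
The second form yields $\|\xi\|_4^2\le2\|Z\|_2$, hence $\|\Delta\ze\|_2=\|\na^2\ze\|_2\le3\|Z\|_2$. The first form yields
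\[
\|Z\|_2^2=\int\Delta\ze\,(\Delta\ze+|\xi|^2)=\int\Delta\ze\,\frac{\Delta(\ze^2)}{2\ze}.
\]
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

We need two weighted substitutes for Korn's inequality.

\begin{lemma}\label{korn}
Every vector field $u\in H^\infty$ satisfies $\|u\|_9^3\le C\int|u|\,|\mathfrak D(u)|^2$.
\end{lemma}

\begin{proof}
Write $D=\mathfrak D(u)$ and $d=\div u$. Then
\[
|\na u|^2=2|D|^2-d^2-\div(u\cdot\na u-du),\qquad u\cdot\na u=2Du-|u|\na|u| .
\]
Multiplying the first identity by $|u|$ and integrating by parts, we get
\[
\int|u||\na u|^2=\int\Big(|u|(2|D|^2-d^2)+\na|u|\cdot(2D-dI)u-|u|\,|\na|u||^2\Big)\le C\int|u||D|^2 .
\]
Now apply Sobolev's inequality to $|u|^{3/2}$.
\end{proof}

\begin{lemma}\label{dual}
Let $f\ge1$ be smooth and bounded, with $\na f\in L^4$. There is $\Gamma\ge0$ with $\|\Gamma\|_4\le C\|\na f\|_4$ such that, for all $a=(a_i)$ and $\mathcal T=(\mathcal T_{ijk})$ in $H^1$,
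\[
\Big|\int\pa_j\mathcal T_{ijk}\,\pa_ka_i\Big|\le C\Big\|\frac{|\div\mathcal T|}f+\frac{f+\Gamma}{f^2}|\mathcal T|\Big\|_2\,\|f\,\mathfrak D(a)\|_2 .
\]
Here $(\div\mathcal T)_{ik}=\pa_j\mathcal T_{ijk}$, and $C$ is absolute.
\end{lemma}

\begin{proof}
Let $\ell(x)$ be the largest $r\le1$ such that $\max f\le2\min f$ on $\overline{B(x,r)}$. The function $\ell$ is positive and $1$-Lipschitz. If $\ell(x)<1$, the oscillation of $f$ on $B(x,\ell(x))$ is at least $f(x)/2$. Morrey's inequality therefore gives
\[
f/\ell\le f+\Gamma,\qquad\Gamma=C\big(\mathcal M(|\na f|^{7/2})\big)^{2/7},
\]
where $\mathcal M$ is the maximal operator. The bound on $\Gamma$ follows from the maximal theorem in $L^{8/7}$.

Choose a maximal disjoint family of balls $B(x_n,\ell_n/10)$, where $\ell_n=\ell(x_n)$. Since $\ell$ is $1$-Lipschitz, the balls $B(x_n,\ell_n/4)$ cover $\R^3$ and the balls $B_n=B(x_n,\ell_n/2)$ have bounded overlap. On $B_n$, the functions $\ell$ and $f$ are comparable to $\ell_n$ and $f(x_n)$. Take a partition of unity $\chi_n\in C_c^\infty(B_n)$ with $|\na\chi_n|\le C/\ell_n$.

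By Korn's inequality on a ball, there are constant matrices $A^n$ with $\|\na a-A^n\|_{L^2(B_n)}\le C\|\mathfrak D(a)\|_{L^2(B_n)}$. Each $\div(\chi_n\mathcal T)$ has zero integral. Hence
\begin{align*}
\Big|\int\pa_j\mathcal T_{ijk}\pa_ka_i\Big|&=\Big|\sum_n\int\pa_j(\chi_n\mathcal T_{ijk})(\pa_ka_i-A^n_{ik})\Big|\\
&\le C\sum_n\big\|f^{-1}(|\div\mathcal T|+|\mathcal T|/\ell)\big\|_{L^2(B_n)}\|f\mathfrak D(a)\|_{L^2(B_n)} .
\end{align*}
The Cauchy--Schwarz inequality and the bounded overlap give the result.
\end{proof}

Finally we record the algebra behind the proof. Put
\[
\nu=b+2,\qquad\vt=1+\te,\qquad\ze=\sqrt\vt,\qquad\beta=\vt\mu'/\mu,\qquad s=\tfrac12-\beta .
\]
By \eqref{mu},
\begin{equation}\label{mub}
c_0\vt^{-\sigma}\le s\le\tfrac12,\qquad c\,\vt^{-\sigma}\ze\le\mu\le C\ze,\qquad c\,\vt^{-\sigma}\ze^{-1}\le\mu'\le C\ze^{-1}.
\end{equation}
In particular $\mu\ge c$ and $|\na\mu|\le C|\na\ze|$. For symmetric matrices let $\A A=2A+b(\tr A)I$ and $\ip A{A'}=\A A:A'$. If $b\ge b_*>-2/3$, then
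\begin{equation}\label{form}
c\big(|A|^2+\nu(\tr A)^2\big)\le\ip AA\le C\nu|A|^2,
\end{equation}
with constants depending only on $b_*$.

\begin{lemma}\label{quad}
For $\te\ge0$, $\eta\in\R$ and symmetric matrices $D,E$, the expression
\[
Q=\mu\ip EE+\beta\mu\eta\ip DE+\tfrac14\big(s\mu\eta^2\ip DD-2\mu\eta\ip DE\big)
\]
satisfies $Q\ge\frac14\mu\ip EE+\frac s{12}\mu\eta^2\ip DD$.
\end{lemma}

\begin{proof}
The mixed terms add up to $-s\mu\eta\ip DE$. We have $s|\eta\ip DE|\le\frac34\ip EE+\frac{s^2}3\eta^2\ip DD$, and $s^2/3\le s/6$.
\end{proof}

\section{A priori estimates (I): lower-order estimates}

Let $(\rho,u,\te)$ be a smooth solution on $[0,T]$, with $b\ge b_*>-2/3$. Set
\[
D=\mathfrak D(u),\qquad d=\div u,\qquad q=\ip DD,\qquad w=\mu q,\qquad\eta=\dot\te/\vt .
\]
The temperature equation reads
\begin{equation}\label{heat}
c_v\rho\vt\eta=\kappa\Delta\te+w-Pd .
\end{equation}
We split off the part of the velocity generated by the pressure. With $p_0=R/\mu(1)$, let
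\begin{gather*}
p=P/\mu-p_0,\qquad z=\nu^{-1}\na\Delta^{-1}p,\qquad v=u-z,\qquad B=\mathfrak D(v),\\
K=2(\na z-\div z\,I),\qquad h=|p|+\nu|\na z| .
\end{gather*}
The matrix $K$ is symmetric and divergence free, and $\A\na z-pI=K$. The total stress is therefore
\begin{equation}\label{stress}
\mathbb T=\mu\A D-PI=\mu(\A B-p_0I+K),
\end{equation}
and the momentum equation becomes
\begin{equation}\label{mom}
\div(\mu\A B)=F,\qquad F=\rho\dot u+(p_0I-K)\na\mu .
\end{equation}
Define the modified acceleration and its strain by
\[
a=\dot u-u\cdot\na v=u_t+u\cdot\na z=v_t+\dot z,\qquad E=\mathfrak D(a).
\]
We estimate the quantities
\begin{align*}
\Psi&=\int\rho(|\dot u|^2+\vt\eta^2),\qquad\Phi=1+\int\rho\Big(\frac12|a|^2+\frac{c_v}8\vt\eta^2\Big),\\
X&=\Phi+\Psi+\int\Big(\mu\ip{\pa_kB}{\pa_kB}+q^2+|\na^2\ze|^2+\frac{|\na\ze|^4}{\ze^2}\Big),\\
Y&=1+\int\big(\mu\ip EE+\vt|\na\eta|^2+w\eta^2\big).
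\end{align*}

\begin{pro}\label{key}
Suppose that, for some $L\ge2$,
\begin{equation}\label{hyp}
\rho\le L\ \text{ on }\R^3\times[0,T],\qquad C_0\le L,\qquad\Psi(0)\le L .
\end{equation}
Then, for $0\le t_1\le t_2\le T$,
\begin{equation}\label{main}
\sup_{[0,T]}X\le C,\qquad\int_{t_1}^{t_2}Y\,dt\le C(1+t_2-t_1).
\end{equation}
The constant depends only on $L,b_*,R,\gamma,\kappa$ and $\mu$. It is independent of $T$, $b$, $\inf\rho_0$ and $\inf\te_0$.
\end{pro}

The proof occupies Lemmas \ref{lower}--\ref{coer}. In this section we assume \eqref{hyp}. The constants $c,C$, and those implicit in $\ls$, have the dependence just stated. We write
\[
A_1\lx A_2\quad\text{if}\quad A_1\le CX^{N\sigma}A_2\ \text{ for an absolute constant }N .
\]
Only finitely many $N$ occur, and none depends on $\sigma$. We fix $\sigma$ so that $N\sigma\le1/100$ for all of them.

Since $(\ze-\sqrt2)^2\le(\sqrt\te-1)^2\le\te-\log\te-1$, the identity \eqref{en} gives
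\begin{equation}\label{en2}
\|\sqrt\rho\,u\|_2+\|\rho-1\|_2+\|\sqrt\rho\,(\ze-\sqrt2)\|_2\le C .
\end{equation}
By \eqref{poin}, $\|\na\ze\|_2^2\le\|\ze-\sqrt2\|_2\|\Delta\ze\|_2\ls(1+\|\na\ze\|_2)X^{1/2}$. Thus
\begin{equation}\label{crude}
\|\ze-\sqrt2\|_{H^2}+\|\ze\|_\infty\ls X^{1/2}.
\end{equation}
In particular $\vt^\sigma\lx1$, so \eqref{mub} gives $\ze\lx\mu$ and $1\lx\mu\mu'$.

\begin{lemma}\label{lower}
At each time,
\begin{gather}
\int w+\int\frac{(P-R)^2}\mu+\|\na\ze\|_2^2\lx X^{1/2},\qquad\|\ze\|_\infty\lx X^{3/8},\qquad\|\ze d\|_2^2\lx X^{7/8},\label{l1}\\
\|h\|_2\lx1,\qquad\|h\|_4\lx X^{3/16},\qquad\|\na u\|_r+\|\na v\|_r\lx X^{1/4}\quad(r=2,4),\label{l2}\\
\|u\|_\infty\lx X^{3/14},\qquad\|u\cdot\na v\|_2^2\lx X^{13/14}.\label{l3}
\end{gather}
\end{lemma}

\begin{proof}
We have $|P-R|\ls|\rho-1|+\rho\ze|\ze-\sqrt2|$. By \eqref{en2} and \eqref{crude}, $\int(P-R)^2/\mu\lx\|\ze\|_\infty\ls X^{1/2}$. Testing the momentum equation with $u$ gives
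\[
\int w=-\int\rho\dot u\cdot u+\int(P-R)d .
\]
Since $\mu d^2\ls w$, this implies $\int w\lx X^{1/2}$. Consequently
\begin{equation}\label{zd}
\|\ze d\|_2^2\lx\|\ze\|_\infty X^{1/2}\ls X .
\end{equation}

Test \eqref{heat} with $\log(\vt/2)$. Using $|\log(\vt/2)|\lx1$ and $\ze|\log(\vt/2)|\lx|\ze-\sqrt2|$, we obtain
\[
4\kappa\|\na\ze\|_2^2=\int(w-Pd-c_v\rho\vt\eta)\log\frac\vt2\lx\int w+\|\ze d\|_2+\Psi^{1/2}\lx X^{1/2}.
\]
The first inequality in \eqref{gn} now gives $\|\ze\|_\infty\lx X^{3/8}$. Inserting this in \eqref{zd} completes \eqref{l1}.

The derivative of $\te/\mu(\te)$ with respect to $\ze$ lies between $0$ and $2\ze/\mu$. Hence $|p|\lx|\rho-1|+\rho|\ze-\sqrt2|$, so that $\|p\|_2\lx1$ and $\|p\|_\infty\lx X^{3/8}$. Since $\|h\|_r\ls\|p\|_r$ for $1<r<\infty$, the bounds on $h$ follow. Korn's inequality gives $\|\na u\|_2^2\ls\int w$ and $\|\na u\|_4^4\ls\int q^2$. This proves \eqref{l2}.

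Finally, test \eqref{heat} with $|u|/\ze$. We have
\[
\na\te\cdot\na\frac{|u|}\ze=2\na\ze\cdot\na|u|-2|u|\frac{|\na\ze|^2}\ze\le2|\na\ze||\na u| .
\]
Therefore
\[
\int\frac{|u|w}\ze\ls\|\sqrt\rho\,u\|_2\big(\Psi^{1/2}+\|\ze d\|_2\big)+\|\na\ze\|_2\|\na u\|_2\lx X^{1/2}.
\]
Lemma \ref{korn} yields $\|u\|_9\lx X^{1/6}$. By \eqref{gn}, $\|u\|_\infty\lx X^{\frac16\cdot\frac37+\frac14\cdot\frac47}=X^{3/14}$. The second bound in \eqref{l3} follows from \eqref{l2}.
\end{proof}

The next lemma bounds the spatial derivatives by the time derivatives.

\begin{lemma}\label{ell}
At each time, $X\lx1+\Psi$ and $X\lx\Phi$.
\end{lemma}

\begin{proof}
Put $q_B=\ip BB$. Multiplying \eqref{mom} by $\Delta v$ and integrating by parts gives
\begin{equation}\label{e1}
\int\mu\ip{\pa_kB}{\pa_kB}-\frac12\int q_B\,\Delta\mu=\int F\cdot\Delta v .
\end{equation}
The identity $\pa_j\pa_kv_i=\pa_jB_{ik}+\pa_kB_{ij}-\pa_iB_{jk}$ shows that $|\na^2v|\ls|\na B|$ pointwise. By \eqref{form}, $\ip{\na z}{\na z}\ls h^2$, so
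\[
\tfrac12q_B-Ch^2\le q\le2q_B+Ch^2 .
\]
Also $|Pd|=\mu|(p+p_0)d|\le\mu(\frac12q+Ch^2+C|d|)$. Concavity of $\mu$ and \eqref{heat} now give
\[
-\Delta\mu\ge-\mu'\Delta\te=\frac{\mu'}\kappa(w-Pd-c_v\rho\vt\eta)\ge\frac{\mu\mu'}{4\kappa}q_B-C\big(h^2+|d|+\rho\ze|\eta|\big).
\]
Insert this in \eqref{e1} and apply Young's inequality and Lemma \ref{lower}:
\begin{align*}
\int\big(\mu\ip{\pa_kB}{\pa_kB}+q_B^2\big)&\lx\Psi+\|h\|_4^4+\|d\|_2^2+\|\na\ze\|_2^2+\|h\|_4^2\Big\|\frac{|\na\ze|^2}\ze\Big\|_2\\
&\lx\Psi+X^{7/8}.
\end{align*}
The same bound follows for $\int q^2$. By \eqref{heat}, $|\Delta\te|/\ze\ls\rho\ze|\eta|+q+h^2+|d|$, so Lemma \ref{hess} gives it for the last two terms of $X$ as well.

By \eqref{l3}, $\Phi\lx\Psi+X^{13/14}$ and $\Psi\lx\Phi+X^{13/14}$. Altogether $X\lx\min\{\Phi,\Psi\}+X^{13/14}$. By the choice of $\sigma$, the last term contributes at most $X/2+C$.
\end{proof}

\begin{lemma}\label{evol}
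For an absolute constant $N$,
\begin{equation}\label{ode}
\Phi'+cX^{-\sigma}Y\le CX^{10/7+N\sigma}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal R=X^{5/7}Y^{1/2}+X^{10/7}$. From $a=u_t+u\cdot\na z$ we get
\begin{equation}\label{Ddot}
\dot D=E+H+u\cdot\na B,\qquad H_{ij}=-\tfrac12(\pa_ju_k\,\pa_kz_i+\pa_iu_k\,\pa_kz_j).
\end{equation}
Moreover $\dot\mu=\beta\mu\eta$, $\dot P=R\rho\vt\eta-Pd$ and $\ip HH\ls h^2|\na u|^2$. Lemma \ref{lower} gives
\begin{equation}\label{err}
\begin{aligned}
&\int\mu\ip HH\ls\int\ze h^2|\na u|^2\lx X^{\frac38+\frac38+\frac12}=X^{5/4},\\
&\int\frac{\dot P^2+P^2\eta^2+P^2d^2}\mu\lx\|\ze\|_\infty\big(\Psi+\|\ze d\|_2^2\big)\lx X^{11/8},\\
&\int\big(wd^2+|D|^2|\na\ze|^2\big)\ls\|\ze\|_\infty X\lx X^{11/8},\\
&\int|u|^2\Big(\mu\ip{\pa_kB}{\pa_kB}+(1+q_B)\frac{|\na\mu|^2}\mu\Big)\lx\|u\|_\infty^2X\lx X^{10/7}.
\end{aligned}
\end{equation}
All four exponents are at most $10/7$.

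\medskip\noindent\textbf{Step I: the momentum equation.}
Write $\mathbb T_t=\dot{\mathbb T}-u\cdot\na\mathbb T$. Use the first expression in \eqref{stress} for $\dot{\mathbb T}$ and the second for $u\cdot\na\mathbb T$. By \eqref{Ddot} the terms containing $u\cdot\na B$ cancel, and
\[
\mathbb T_t=\mu\A(E+H)+\beta\mu\eta\A D-\dot PI-(u\cdot\na\mu)(\A B-p_0I)-u\cdot\na(\mu K).
\]
Differentiate $\rho a+\rho u\cdot\na v=\div\mathbb T$ in time, test with $a$, and use $\rho_t=-\div(\rho u)$. This gives
\begin{equation}\label{m1}
\frac12\frac d{dt}\int\rho|a|^2+\int\big(\mu\ip EE+\beta\mu\eta\ip DE\big)=I_1+I_2+I_3,
\end{equation}
where
\begin{align*}
I_1&=-\int\rho u\cdot\na\Big(\frac12|a|^2+(u\cdot\na v)\cdot a\Big)-\int\rho\big((a-u\cdot\na z)\cdot\na v+u\cdot\na(a-\dot z)\big)\cdot a,\\
I_2&=\int\big(-\mu\ip HE+(u\cdot\na\mu)\ip BE+(\dot P-p_0u\cdot\na\mu)\tr E\big),\\
I_3&=\int u\cdot\na(\mu K):E .
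\end{align*}
By \eqref{err}, $|I_2|\lx\mathcal R$.

For $I_1$, note that $\div\dot z-\dot p/\nu$ and $\curl\dot z$ are bounded by $C|\na u||\na z|$. Also $|\dot p|\lx\rho\ze(|\eta|+|d|)$. Hence $\|\na\dot z\|_2\lx X^{1/2}$. Furthermore $\|a\|_6\ls\|\na a\|_2\ls Y^{1/2}$, and $\|\sqrt\rho\,a\|_2+\|\na^2v\|_2\ls X^{1/2}$. Thus
\begin{align*}
|I_1|\ls{}&\|u\|_\infty X^{1/2}\Big(Y^{1/2}+\|\na\dot z\|_2+(\|\na u\|_4+\|\na z\|_4)\|\na v\|_4\Big)\\
&+\|u\|_\infty^2\big(X+\|\na v\|_2Y^{1/2}\big)+\|\na v\|_4\|\sqrt\rho\,a\|_2^{5/4}\|a\|_6^{3/4}\\
\lx{}&X^{5/7}Y^{1/2}+X^{10/7}+X^{7/8}Y^{3/8}.
\end{align*}
Since $X^{7/8}Y^{3/8}\le(X^{5/7}Y^{1/2})^{3/4}(X^{10/7})^{1/4}$, we get $|I_1|\lx\mathcal R$.

For $I_3$, put $\mathcal T_{ijk}=\mu K_{ij}u_k$. Two integrations by parts give
\[
I_3=-\int d\,\mu K:E+\int\pa_j\mathcal T_{ijk}\,\pa_ka_i .
\]
Because $\div K=0$, we have $|\div\mathcal T|\ls\ze h|\na u|+|u|h|\na\ze|$. Also $|\mathcal T|\ls\ze h|u|$. Apply Lemma \ref{dual} with $f=\sqrt\ze$, for which $\|\na f\|_4\ls X^{1/4}$ and $\|fE\|_2^2\lx Y$. We obtain
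\begin{align*}
|I_3|^2&\lx Y\Big(\int\ze h^2|\na u|^2+\|u\|_\infty^2\int h^2\big(|\na f|^2+\Gamma^2+\ze\big)\Big)\\
&\lx Y\big(X^{5/4}+X^{\frac37+\frac78}\big)\ls X^{10/7}Y .
\end{align*}

\medskip\noindent\textbf{Step II: the temperature equation.}
Apply $\pa_t+\div(u\,\cdot)$ to \eqref{heat} and test with $\eta$. Using \eqref{heat} once more, the left side is
\begin{align*}
c_v\int\rho\ddot\te\,\eta&=\frac{c_v}2\frac d{dt}\int\rho\vt\eta^2+\frac{c_v}2\int\rho\vt\eta^3\\
&=\frac{c_v}2\frac d{dt}\int\rho\vt\eta^2-\kappa\int\eta\na\te\cdot\na\eta+\frac12\int(w-Pd)\eta^2 .
\end{align*}
Since $\na\dot\te=\vt\na\eta+\eta\na\te$, integration by parts gives
\[
\int\big(\Delta\te_t+\div(u\Delta\te)\big)\eta=-\int\vt|\na\eta|^2-\int\eta\na\te\cdot\na\eta+\int(2D-dI)\na\te\cdot\na\eta .
\]
The two terms containing $\eta\na\te\cdot\na\eta$ cancel. With $H_1=H+u\cdot\na B$, we have $\dot w=\beta\eta w+2\mu\ip D{E+H_1}$ and $\dot d=\tr(E+H_1)$. Therefore
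\begin{equation}\label{h1}
\frac{c_v}2\frac d{dt}\int\rho\vt\eta^2+\kappa\int\vt|\na\eta|^2+\int\big(sw\eta^2-2\mu\eta\ip DE\big)=J_1+J_2+J_3,
\end{equation}
where
\begin{gather*}
J_1=\int\eta\Big(2\mu\ip D{H_1}+d\big(w-\dot P-Pd+\tfrac12P\eta\big)\Big),\\
J_2=-\int P\eta\tr(E+H_1),\qquad J_3=\kappa\int(2D-dI)\na\te\cdot\na\eta .
\end{gather*}
The integrand of $J_1$ is at most a constant times
\[
\sqrt w\,|\eta|\Big(\sqrt{\mu\ip{H_1}{H_1}}+\sqrt w\,|d|+\mu^{-1/2}\big(|\dot P|+P|d|+P|\eta|\big)\Big).
\]
In $J_2$ we pair $P\eta/\sqrt\mu$ with $\sqrt\mu\,\tr(E+H_1)$. In $J_3$ we pair $|D||\na\ze|$ with $\ze|\na\eta|$. By \eqref{err}, $|J_1|+|J_2|+|J_3|\lx\mathcal R$.

\medskip\noindent\textbf{Step III: the sum.}
Add \eqref{m1} and one quarter of \eqref{h1}. With $Q$ as in Lemma \ref{quad},
\[
\Phi'+\int Q+\frac\kappa4\int\vt|\na\eta|^2\lx\mathcal R .
\]
By \eqref{mub} and \eqref{crude}, $s\ge cX^{-\sigma}$. Lemma \ref{quad} and Young's inequality now give \eqref{ode}.
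\end{proof}

\begin{lemma}\label{coer}
At each time, $X^{3/2}\lx Y$.
\end{lemma}

\begin{proof}
Test the momentum equation with $a$, and \eqref{heat} with $\eta$:
\begin{align}
\int\rho|a|^2&=-\int\rho(u\cdot\na v)\cdot a-\int\mu\ip DE+\int(P-R)\tr E,\label{c1}\\
c_v\int\rho\vt\eta^2&=-2\kappa\int\ze\na\ze\cdot\na\eta+\int w\eta-\int Pd\,\eta .\notag
\end{align}
By Lemma \ref{lower} and Young's inequality,
\[
\Phi\lx1+\|u\cdot\na v\|_2^2+\|\ze d\|_2^2+X^{1/4}Y^{1/2}\lx X^{13/14}+X^{1/4}Y^{1/2}.
\]
By Lemma \ref{ell} the same bound holds for $X$. Absorbing $X^{13/14}$ as before and using $X,Y\ge1$, we get $X\lx X^{1/4}Y^{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Lemma \ref{coer} gives $X^{-\sigma}Y\ge cX^{3/2-N\sigma}$. Since $\frac32-\frac1{100}>\frac{10}7+\frac1{100}$, inequality \eqref{ode} implies
\[
\Phi'+c\,\Phi+cX^{-\sigma}Y\le C .
\]
By Lemma \ref{ell} and \eqref{hyp}, $\Phi(0)\le X(0)\le C$. Hence $\Phi\le C$ on $[0,T]$, and then $X\le C$ by Lemma \ref{ell}. Integrating the differential inequality gives the bound on $Y$.
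\end{proof}

From Proposition \ref{key}, Lemma \ref{lower}, \eqref{poin} and \eqref{en} we obtain, for each $2\le r<\infty$,
\begin{equation}\label{sum}
\begin{gathered}
\|\te-1\|_{H^2}+\|u\|_{H^1}+\|u\|_\infty+\|\na u\|_4+\|\na v\|_{H^1}+\|h\|_r\le C,\\
\int_0^T\!\!\int\big(w+|\na\te|^2\big)\le C .
\end{gathered}
\end{equation}
We turn to the density. Put $g=\nu\div v$, which plays the role of the effective viscous flux. The continuity equation becomes
\begin{equation}\label{rho}
\nu(\pa_t+u\cdot\na)\log\rho=-p-g .
\end{equation}

\begin{lemma}\label{flux}
Let $\omega(t)=\nu^{-1}+\int(w+|\na\te|^2)$. Then
\begin{gather}
\|\na g\|_4+\|\na^2v\|_4+\|g\|_\infty+\|\na v\|_\infty\ls Y^{1/2},\label{f1}\\
\|g\|_\infty+\|\te-1\|_\infty\ls\omega^{1/18}Y^{1/2}.\label{f2}
\end{gather}
\end{lemma}

\begin{proof}
Equation \eqref{mom} can be written in the two forms
\[
\na(\mu g)=F-2\div\big(\mu(B-\tr B\,I)\big),\qquad\na g-\curl\curl v=\mu^{-1}(F-\A B\,\na\mu).
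\]
The first form and \eqref{sum} give
\begin{equation}\label{g6}
\|g\|_6\ls\|F\|_2+\|\na v\|_6\le C .
\end{equation}
For the second, note that $|\A B|\ls|\na v|+|g|$ and $\|F\|_4\ls1+\|a\|_6\ls Y^{1/2}$. The Helmholtz decomposition and \eqref{gn} yield
\begin{align*}
\|\na g\|_4+\|\na^2v\|_4&\ls Y^{1/2}+\big(\|g\|_{12}+\|\na v\|_{12}\big)\|\na\te\|_6\\
&\ls Y^{1/2}+\big(\|\na g\|_4+\|\na^2v\|_4\big)^{1/3}.
\end{align*}
Young's inequality and \eqref{gn} give \eqref{f1}.

Next, $\omega\le C$ and $\|\na v\|_2^2\ls\|\na u\|_2^2+\nu^{-2}\ls\omega$. Hence $\|\na v\|_6\le\|\na v\|_2^{1/3}\|\na v\|_\infty^{2/3}\ls\omega^{1/6}Y^{1/3}$. By \eqref{form}, $\|\tr E\|_2^2\ls Y/\nu$, so \eqref{c1} gives $\|\sqrt\rho\,a\|_2^2\ls\omega^{1/2}Y^{1/2}$. As $|K|\ls h/\nu$, it follows that $\|F\|_2\ls\omega^{1/4}Y^{1/4}$. Now \eqref{g6} gives $\|g\|_6\ls\omega^{1/6}Y^{1/2}$. The bound on $\|g\|_\infty$ follows from \eqref{gn} and \eqref{f1}. Finally, \eqref{gn} and \eqref{sum} give $\|\te-1\|_\infty\ls\omega^{1/4}$.
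\end{proof}

\begin{lemma}\label{dens}
Let $M\ge2$. There is $b_0\ge0$, depending only on $M,R,\gamma,\kappa,\mu$, such that if $b\ge b_0$, $\rho_0\le M$ and \eqref{hyp} holds with $L=8M^2$, then $\rho\le2M$ on $\R^3\times[0,T]$.
\end{lemma}

\begin{proof}
Take $b_*=0$. We have $|p-p_0(\rho-1)|\ls\|\te-1\|_\infty$. By \eqref{rho}, \eqref{f2} and $Y\ge1$, for every $\delta>0$,
\[
\nu(\pa_t+u\cdot\na)\log\rho\le-p_0(\rho-1)+\delta Y+C_\delta\,\omega .
\]
By \eqref{main} and \eqref{sum},
\[
\int_{t_1}^{t_2}(\delta Y+C_\delta\omega)\,dt\le\big(C\delta+C_\delta\nu^{-1}\big)(t_2-t_1)+C'_\delta .
\]
Choose $\delta$, and then $b_0$, so that the coefficient of $t_2-t_1$ is at most $p_0$.

Suppose $\rho(x,t_2)>M$. Follow the particle path through $(x,t_2)$ back to the last time $t_1$ at which $\rho=M$. Between these times $\rho-1\ge1$, so $\nu\log(\rho(x,t_2)/M)\le C'_\delta$. It remains to increase $b_0$ so that $C'_\delta/\nu\le\log2$.
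\end{proof}

\section{A priori estimates (II): higher-order estimates}

We keep a smooth solution satisfying \eqref{hyp}. Constants may now depend also on $b$, on an upper bound for $T$, and on $\|\na\rho_0\|_2+\|\na\rho_0\|_4$.

\begin{lemma}\label{strong}
All the norms in \eqref{class} are bounded by a constant independent of $\inf\rho_0$ and $\inf\te_0$.
\end{lemma}

\begin{proof}
For $r=2,4$ we have $\|\na^2z\|_r\ls\|\na p\|_r\ls1+\|\na\rho\|_r$. By \eqref{bkm}, \eqref{sum} and \eqref{f1},
\[
\|\na u\|_\infty\ls Y^{1/2}+\log(e+\|\na\rho\|_4),\qquad\|\na^2u\|_r\ls Y^{1/2}+\|\na\rho\|_r .
\]
The continuity equation gives
\[
\frac d{dt}\|\na\rho\|_r\ls\|\na u\|_\infty\|\na\rho\|_r+\|\na^2u\|_r .
\]
Gr\"onwall's inequality bounds first $\log(e+\|\na\rho\|_4)$ and then $\|\na\rho\|_2$. With \eqref{sum}, this bounds $u$ in $L^\infty H^2\cap L^2W^{2,4}$ and $\rho_t$ in $L^\infty(L^2\cap L^4)$.

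By \eqref{poin} and \eqref{main}, $a$ and $\eta$ are bounded in $L^2H^1$. The bounds on the time derivatives follow from $u_t=a-u\cdot\na z$ and $\te_t=\vt\eta-u\cdot\na\te$. Finally, $\|w\|_4\ls\|\na u\|_\infty\|\na u\|_4$, so \eqref{heat} bounds $\Delta\te$ in $L^2L^4$.
\end{proof}

\begin{lemma}\label{smooth}
The functions $\rho$ and $\te$ are bounded away from zero, and $(\rho-1,u,\te-1)$ is bounded in $L^\infty H^3$. The bounds depend in addition on $\inf\rho_0$, $\inf\te_0$ and the $H^3$ norm of the data.
\end{lemma}

\begin{proof}
The lower bounds follow from \eqref{low} and Lemma \ref{strong}. Let $V=(u,\te-1)$ and $\mathcal LV=(\Delta u+(1+b)\na\div u,\ \Delta\te)$. Then
\[
\mathcal LV=\Big(\mu^{-1}(\rho\dot u+\na P-\A D\,\na\mu),\ \kappa^{-1}(c_v\rho\dot\te-w+Pd)\Big).
\]
Multiplication by $\rho$, or by a smooth function of $\te$, is bounded on $H^1$. Hence
\[
\|V\|_{H^3}\ls k+\|\na^2\rho\|_2,\qquad k=1+\|\dot u\|_{H^1}+\|\dot\te\|_{H^1}+\|u\|_{W^{2,4}},
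\]
and $k$ is bounded in $L^2(0,T)$. Also $\frac d{dt}\|\na^2\rho\|_2\ls\|\na u\|_\infty\|\na^2\rho\|_2+\|u\|_{H^3}$. Therefore $\rho-1$ is bounded in $L^\infty H^2$ and $V$ in $L^2H^3$.

Now write $V_t-\Lambda\mathcal LV=G$, where $\Lambda=\operatorname{diag}\big((\mu/\rho)I,\ \kappa/(c_v\rho)\big)$. Each term of $G$ is a smooth function of $(\rho,V)$ times $\na\rho$, $\na V$ or $\na V\otimes\na V$. Since $H^2$ is an algebra,
\[
\|G\|_{H^2}\ls\|\rho-1\|_{H^3}+(1+\|V\|_{H^3})\|V\|_{H^3}.
\]
Moreover,
\[
\|[\na^2,\Lambda]\mathcal LV\|_2\ls\|\na\Lambda\|_6\|\na^3V\|_3+\|\na^2\Lambda\|_2\|\na^2V\|_\infty\ls\|\na^3V\|_2^{1/2}\|\na^4V\|_2^{1/2}.
\]
Apply $\na^2$ to the equation for $V$ and test with $-\mathcal L\na^2V$. Combine the result with the transport estimate
\[
\frac d{dt}\|\rho-1\|_{H^3}\ls\|u\|_{H^3}\|\rho-1\|_{H^3}+\|u\|_{H^4}.
\]
The quantity $\mathcal N=1+\|\rho-1\|_{H^3}^2-\int\mathcal L\na^2V\cdot\na^2V$ is equivalent to $1+\|(\rho-1,V)\|_{H^3}^2$, and we obtain
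\[
\mathcal N'+c\|\na^4V\|_2^2\le C(1+\|V\|_{H^3}^2)\,\mathcal N .
\]
Gr\"onwall's inequality concludes the proof.
\end{proof}

\section{Proofs of Theorems \ref{th1} and \ref{th2}}

\begin{pro}\label{cont}
A smooth solution can be continued past any finite time up to which its density is bounded above. If $\rho_0\le M$, $\max\{C_0,\Psi(0)\}\le8M^2$ and $b\ge b_0$, with $M,b_0$ as in Lemma \ref{dens}, then it is global and $\rho\le2M$.
\end{pro}

\begin{proof}
The first assertion follows from Lemmas \ref{loc} and \ref{smooth}. For the second, $\|\rho(t)\|_\infty$ is continuous in time. By Lemma \ref{dens} it stays at most $2M$ as long as it is at most $8M^2$, so it never exceeds $2M$.
\end{proof}

In vacuum the equations for $(u,\te)$ reduce to a nonlinear elliptic system, so uniqueness needs a structural argument. We use Lemma \ref{quad} again, together with the Picone-type identity of Brezis--Oswald \cite{BO}.

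\begin{lemma}\label{stab}
Let $(\rho_i,u_i,\te_i)$, $i=1,2$, be strong solutions on $[0,T]$, and write $[f]=f_1-f_2$. Then
\[
Z(t)=\int\big([\rho]^2+\rho_1|[u]|^2+c_v\rho_1[\ze]^2\big)
\]
satisfies $Z(t)\le CZ(0)$. The constant depends only on $T$, the coefficients, and the norms \eqref{class} of the two solutions.
\end{lemma}

\begin{proof}
The temperature equation is equivalent to
\[
c_v\rho\dot\ze-\kappa\Big(\Delta\ze+\frac{|\na\ze|^2}\ze\Big)=\frac{w-Pd}{2\ze}.
\]
Test the difference of these equations with $[\ze]$, test the difference of the momentum equations with $[u]$, and add. With $y=\log(\ze_1/\ze_2)$, the conduction terms give
\[
\kappa\int\Big(|\na[\ze]|^2-\Big[\frac{|\na\ze|^2}\ze\Big][\ze]\Big)=\kappa\int\ze_1\ze_2|\na y|^2 .
\]
The viscous terms give the integral of $[\mu\A D]:[D]-\frac12[w/\ze][\ze]$. Write both differences as integrals along the segment $(D_\tau,\ze_\tau)$, $0\le\tau\le1$, from $(D_2,\ze_2)$ to $(D_1,\ze_1)$. The expression becomes $\int_0^1Q\,d\tau$, with $Q$ evaluated at $\ze=\ze_\tau$, $D=D_\tau$, $E=[D]$ and $\eta=2[\ze]/\ze_\tau$. By Lemma \ref{quad} it is at least $c|[D]|^2$. The total dissipation therefore controls
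\[
Z_1=\|\na[u]\|_2^2+\|[u]\|_6^2+\|[\ze]\|_6^2 .
\]

The remaining integrands come from the inertia and the pressure. They are bounded by a constant times
\begin{align*}
&|[\rho]|\big(|\dot u_2||[u]|+(|\dot\ze_2|+|d_2|)|[\ze]|\big)+\big(|[\rho]|+\rho_1|[\ze]|\big)|\na[u]|\\
&\qquad+\rho_1\big(|\na u_2|+|\na\ze_2|\big)\big(|[u]|^2+[\ze]^2\big).
\end{align*}
The continuity equations give
\[
\frac d{dt}\|[\rho]\|_2^2\ls\|\na u_1\|_\infty\|[\rho]\|_2^2+\big(\|\rho_2\|_\infty+\|\na\rho_2\|_3\big)Z_1^{1/2}\|[\rho]\|_2 .
\]
By H\"older's and Young's inequalities,
\[
Z'\le C\big(1+\|(\dot u_2,\dot\ze_2,d_2)\|_3^2+\|(\na u_1,\na u_2,\na\ze_2)\|_\infty\big)Z .
\]
The coefficient is integrable in time by \eqref{class}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Choose $M\ge2$ so that \eqref{M} holds.

\medskip\noindent\textbf{Step I: approximation.}
We lift the data away from zero, as in \cite{HL,LLL}. For $0<\delta<\frac12$ put
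\[
\rho_0^\delta=\frac{\rho_0+\delta}{1+\delta},\qquad\te_0^\delta=\frac{\te_0+\delta}{1+\delta}.
\]
The two convex functions in $\mathcal E$ have their minima at $1$, so
\[
\mathcal E(\rho_0^\delta,u_0,\te_0^\delta)\le C_0+O(\delta|\log\delta|).
\]
The left sides of \eqref{comp} change by $O(\delta)$ in $L^2$.

Now take $\delta=\delta_n\to0$ and mollify $(\rho_0^\delta,u_0,\te_0^\delta)$. Choose the mollification scale so small that both statements remain true and the density is at least $\rho_0/2+\delta/4$. This gives positive smooth data that converge to $(\rho_0,u_0,\te_0)$ in $(H^1\cap W^{1,4})\times H^2\times H^2$. For large $n$ they satisfy
\begin{equation}\label{app}
\rho_0^n\le M,\qquad C_0^n\le2M,\qquad\Psi^n(0)\le8M^2 .
\end{equation}
Let $(\rho^n,u^n,\te^n)$ be the corresponding smooth solutions.

Suppose that the $\rho^n$ are uniformly bounded on some interval $[0,T]$. Then Lemma \ref{strong} bounds the solutions uniformly in the class \eqref{class}. A subsequence converges locally uniformly, with $(u^n,\te^n)$ converging in $C([0,T];H^1_{\rm loc})$. The limit is a strong solution on $[0,T]$ with the given data. It is unique by Lemma \ref{stab}: in that proof, $Z\equiv0$ forces $Z_1=0$ almost everywhere.

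\medskip\noindent\textbf{Step II: local existence.}
Let $L\ge8M^2$. Let $T_n\in(0,\infty]$ be the first time at which $\|\rho^n\|_\infty=2L$. By Proposition \ref{cont}, the $n$th solution exists up to $T_n$. Since $-p\le p_0$, the estimates \eqref{rho}, \eqref{f1} and \eqref{main} give
\[
\|\rho^n(t_2)\|_\infty\le\|\rho^n(t_1)\|_\infty\,e^{C\sqrt{t_2-t_1}}\qquad(0\le t_1\le t_2\le T_n,\ \ t_2-t_1\le1).
\]
Hence there is $\tau=\tau(L)\in(0,\frac12)$ such that $\|\rho^n\|_\infty$ needs a time longer than $2\tau$ to double within $[0,T_n]$. In particular $T_n>2\tau$. By Step I a unique strong solution exists on a maximal interval $[0,T^*)$ with $T^*>0$.

\medskip\noindent\textbf{Step III: continuation.}
Suppose that $T^*<\infty$ and that \eqref{crit} fails. Choose $L\ge8M^2$ so that $\rho\le L-1$ on $[0,T^*)$. On $[0,\min\{T_n,T^*-\tau\}]$, Lemmas \ref{strong} and \ref{stab} show that $\rho^n-\rho\to0$ in $L^2$, uniformly in time. Interpolation with the $W^{1,4}$ bound gives the same convergence in $L^\infty$. So $\rho^n\le L$ on this interval when $n$ is large.

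If $T_n\le T^*+\tau$, then $\|\rho^n\|_\infty$ would double on $[T_n-2\tau,T_n]$, which is impossible. Thus $T_n>T^*+\tau$ for large $n$. Step I then extends the solution beyond $T^*$, a contradiction.

The assertion about smooth data follows from Proposition \ref{cont} and uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Take $b_0$ from Lemma \ref{dens}. By \eqref{app} and Proposition \ref{cont}, the approximate solutions are global and $\rho^n\le2M$. Step I above gives $T^*=\infty$ and $\rho\le2M$. Estimate \eqref{unif} follows from \eqref{sum}.

By \eqref{main}, \eqref{sum} and the formulas $u_t=a-u\cdot\na z$ and $\te_t=\vt\eta-u\cdot\na\te$, the approximations satisfy
\[
\sup_{t\ge0}\int_t^{t+1}\big(\|u_t\|_6^2+\|\na\te_t\|_2^2\big)\le C .
\]
This bound passes to the limit. Hence $\|u\|_6+\|\na\te\|_2$ is uniformly continuous on $[0,\infty)$. It is square integrable by \eqref{unif}, so it tends to zero. Now \eqref{gn} and \eqref{sum} give \eqref{lim}.
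\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Extend $\rho_0,\te_0$ and the first two components of $u_0$ evenly in $x_3$, and the third component oddly. The boundary conditions ensure that the extended $(u_0,\te_0-1)$ lies in $H^2(\R^3)$, so the extended data are admissible. By uniqueness the solution keeps this symmetry, and its restriction satisfies the boundary conditions. Conversely, every strong solution in the half-space reflects to a strong solution in $\R^3$.
\end{proof}

\end{document}
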